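\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{que}{Question}

\newcommand\mvd[2]{\left[ #1 \twoheadrightarrow #2 \right]}
\newcommand\jd[1]{\mathord\bowtie[#1]}
\newcommand\row[1]{\langle #1\rangle}
\newcommand\cl{\mathrm{cl}}
\newcommand\var{\mathrm{var}}
\newcommand\Imp{\mathrm{Imp}}
\newcommand\EXP{\mathrm{EXPTIME}}
\renewcommand\models\vDash

\title{Lossless joins under multivalued dependence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the complexity of deciding whether a set of multivalued dependence atoms forces a team to be the join of some given projections. The problem is complete for exponential time, and so is the implication problem for join dependencies. The best earlier lower bound known to us is NP-hardness, from the early 1980s.

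Three projections and a two-element domain are enough. More generally, for each fixed shape of the decomposition the problem is solvable in polynomial time if the shape is acyclic, and is EXPTIME-complete otherwise.
\end{abstract}

\keywords{Team semantics, Multivalued dependence, Join dependency, Implication problem, Generalized quantifiers}

\maketitle

\section{Introduction}

An independence statement says that a body of data can be cut into two pieces and reassembled without loss. Several such statements may together guarantee that the data can be cut into more pieces, in a pattern that none of them mentions. This paper determines how hard it is to recognize when that happens.

The statements in question are the multivalued dependencies of database theory. Engstr\"om \cite{Eng} brought them into team semantics as the atoms that govern the scope of generalized quantifiers, and drew attention to their consequence relation and to their description by joins and pullbacks. When the conclusion is a decomposition into two pieces, consequence is decidable in polynomial time. We show that with three pieces it is complete for exponential time. This settles the complexity of the implication problem for join dependencies, which to our knowledge has been open for over forty years.

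\subsection{Generalized quantifiers and multivalued dependence}

Let $U$ be a finite set of variables. A \emph{team} over $U$ is a set of assignments $s:U\to M$, for some set $M$. Assignments and teams are \emph{Boolean} if $M=\{0,1\}$. For $B\subseteq U$, let $s[s'/B]$ be the assignment that agrees with $s'$ on $B$ and with $s$ outside $B$.

\begin{defin}
Let $A,B\subseteq U$. A team $X$ over $U$ satisfies the \emph{multivalued dependence atom} $\mvd AB$ if $s[s'/B]\in X$ for all $s,s'\in X$ that agree on $A$.
\end{defin}

We call the passage from $s,s'$ to $s[s'/B]$ an \emph{exchange}, and $A$ and $B$ the \emph{left} and \emph{right sides} of the atom. Commas inside an atom denote unions. The meaning of an atom depends on $U$, and in a set of atoms $U$ is always fixed.

In the semantics of \cite{Eng}, if $Q$ is a monotone quantifier of type $\langle n\rangle$, then $Qv_1\ldots v_n\,\varphi$ is true in $M$ when some relation in the local quantifier $Q_M$, viewed as a team over $\{v_1,\ldots,v_n\}$, satisfies $\varphi$. Thus
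$$Qxy\,\bigl(\mvd{\emptyset}{y}\land R(x,y)\bigr)$$
says that $R$ includes a Cartesian product belonging to $Q_M$. A product is also what Barwise's reading of branching \cite{Bar} asks for. Several atoms put several constraints on the same witness, and one wants to know what form the witness is then forced to take.

\subsection{Joins and their shapes}

Let $U_1,\ldots,U_m$ be sets with union $U$. An assignment $u$ is in the \emph{join} of the projections of $X$ to these sets if, for each $i$, some member of $X$ agrees with $u$ on $U_i$.

\begin{defin}
A team $X$ satisfies the \emph{join dependency} $\jd{U_1,\ldots,U_m}$ if every assignment in this join belongs to $X$.
\end{defin}

The $U_i$ are the \emph{components} of the dependency. A component included in another one can be dropped. The atom $\mvd AB$ is equivalent to the join dependency with the two components $A\cup B$ and $A\cup(U\setminus B)$, see Fagin \cite{Fag}. The simplest new case is the \emph{triangle}
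$$\triangle(Z_1,Z_2,Z_3)=\jd{Z_2\cup Z_3,\ Z_1\cup Z_3,\ Z_1\cup Z_2},$$
where $Z_1,Z_2,Z_3$ partition $U$.

A \emph{shape} is a finite hypergraph $H=(N,E)$ in which every vertex lies in an edge. A map $h:U\to N$ places the variables at the vertices, and gives the join dependency $J_h$ with components $h^{-1}[e]$, $e\in E$. Two vertices are \emph{adjacent} if they share an edge. The shape is \emph{acyclic} if every set of pairwise adjacent vertices lies in an edge and every cycle of length at least four in the adjacency graph has a chord. Otherwise it is \emph{cyclic}. This is one of the equivalent definitions of acyclicity in \cite{BFMY}.

\subsection{The implication problem}

We write $D\models J$ if every team over $U$ that satisfies all members of $D$ satisfies $J$. When $D$ and $J$ consist of multivalued dependence atoms, this relation has a finite axiomatization \cite{BFH} and is decidable in polynomial time, by a theorem of Beeri \cite{Bee}. For the embedded versions of the atoms it is undecidable, by a theorem of Herrmann \cite{Her}.

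Join dependencies lie between these cases. Aho, Beeri and Ullman \cite{ABU} studied the \emph{lossless join problem}, in which $J$ is a join dependency. They solved it in polynomial time when $D$ consists of functional dependencies, and extended their method to multivalued dependencies. The general form of the method, the chase \cite{MMS}, runs in exponential time. Maier, Sagiv and Yannakakis \cite{MSY} proved NP-hardness when $D$ may contain functional and join dependencies, and Fischer and Tsou \cite{FT} proved it when $D$ contains only multivalued ones. For the much larger class of full implicational dependencies, Chandra, Lewis and Makowsky \cite{CLM} proved $\EXP$-completeness. See \cite{AHV} for an account of this work.

For a shape $H=(N,E)$, let $\Imp(H)$ be the following problem: given a set $D$ of multivalued dependence atoms over $U$ and a map $h:U\to N$, decide whether $D\models J_h$.

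\begin{thm}\label{main}
\leavevmode
\begin{enumerate}
\item Deciding whether a set of multivalued dependence atoms implies a triangle is $\EXP$-complete. The same holds if only Boolean teams are considered.
\item For every shape $H$, the problem $\Imp(H)$ is solvable in polynomial time if $H$ is acyclic, and is $\EXP$-complete if $H$ is cyclic.
\item The implication problem for join dependencies is $\EXP$-complete.
\end{enumerate}
\end{thm}

Hardness is with respect to polynomial time many-one reductions. The upper bounds are classical, and the lower bounds are our contribution. The difficulty is that an atom cannot mention a value. It applies to every pair of assignments that agree on its left side, whether or not the pair was meant to take part in a computation. Moreover, a triangle supplies only three assignments to start from. Section~\ref{sec:closure} deals with the first obstacle, and Section~\ref{sec:triangle} with the second. Section~\ref{sec:shapes} treats the other shapes.

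\section{Closing a team}\label{sec:closure}

Let $D$ be a finite set of join dependencies, possibly multivalued dependence atoms. For a finite team $T$, let $\cl_D(T)$ be the least team that includes $T$ and satisfies $D$. It is obtained by repeatedly adding the assignments that $D$ demands. In the process no variable receives a value that it does not already take in $T$.

The next lemma is the chase of \cite{ABU,MMS}. Let $\mathbf 0$ be the assignment with constant value $0$.

\begin{lemma}\label{chase}
Let $J=\jd{U_1,\ldots,U_m}$, and let $t_i(x)$ be $0$ for $x\in U_i$ and $i$ for $x\notin U_i$. Then
$$D\models J\quad\text{iff}\quad \mathbf 0\in\cl_D(\{t_1,\ldots,t_m\}).$$
In particular, $D\models J$ is decidable in exponential time.
\end{lemma}
\begin{proof}
The closure satisfies $D$, and $\mathbf 0$ is in the join of its projections to the $U_i$. This gives one direction.

For the other, let $X$ satisfy $D$, and let $s_i\in X$ agree with $u$ on $U_i$ for each $i$. For $t:U\to\{0,\ldots,m\}$ put $t^*(x)=u(x)$ if $t(x)=0$, and $t^*(x)=s_i(x)$ if $t(x)=i>0$. The map $t\mapsto t^*$ acts on each variable separately, so the team $\{t\mid t^*\in X\}$ satisfies $D$. It contains each $t_i$, since $t_i^*=s_i$. Hence it contains $\mathbf 0$, which means that $u\in X$.

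The closure has at most $(m+1)^{|U|}$ members, and can be computed in time polynomial in that number and in the size of $D$.
\end{proof}

In this section we show that membership in $\cl_D(T)$ is hard when $T$ may be chosen freely.

\subsection{Alternation and exchanges}

We begin with a problem that involves a single atom. The rest of the work is done by equivalence relations on the solutions of a propositional formula.

\begin{defin}
An \emph{exchange system} consists of
\begin{itemize}
\item a finite set $V$ of propositional variables, partitioned into $V_0,V_1,V_2$;
\item a set $\Gamma$ of clauses, each with at most three variables, all in $V_0\cup V_1$ or all in $V_0\cup V_2$, such that every variable occurs in some clause;
\item three sets $K_1,K_2,K_3\subseteq V$;
\item two \emph{solutions} $\sigma_0,\sigma_1$, that is, Boolean assignments on $V$ satisfying $\Gamma$.
\end{itemize}
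A set $S$ of solutions is \emph{saturated} if
\begin{enumerate}
\item[(S1)] every solution that agrees with a member of $S$ on some $K_k$ is in $S$, and
\item[(S2)] $S$ satisfies $\mvd{V_0}{V_1}$.
\end{enumerate}
\end{defin}

The set of all solutions is saturated, and so is any intersection of saturated sets. Hence there is a least saturated set containing $\sigma_0$. We call the system \emph{positive} if $\sigma_1$ belongs to this set.

Condition (S1) is symmetric, whereas an inference from two premises to a conclusion must not be reversible. The asymmetry comes from (S2). Two opposite corners of a square yield the other two. We use one of these as the conclusion and leave the other unused. Going backwards would need both.

\begin{lemma}\label{exchange}
Deciding whether an exchange system is positive is $\EXP$-hard.
\end{lemma}
\begin{proof}
Every language in $\EXP$ is accepted by an alternating Turing machine that works in polynomial space \cite{CKS}. Fix such a machine, with two successors for each non-halting configuration, and fix an input.

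The \emph{statements} are the configurations within the space bound, together with an extra symbol $\top$. A \emph{rule} is a triple $u=(u_1,u_2,u_3)$ of statements such that one of the following holds:
\begin{itemize}
\item $u_3$ is accepting and $u_1=u_2=\top$;
\item $u_3$ is existential and $u_1=u_2$ is one of its successors;
\item $u_3$ is universal and $u_1,u_2$ are its successors.
\end{itemize}
The \emph{derivable} statements form the least set that contains $\top$ and contains $u_3$ whenever it contains $u_1$ and $u_2$, for each rule $u$. The input is accepted iff the initial configuration is derivable.

An \emph{address} is a statement or a rule. A \emph{state} is a triple $(u,i,j)$, where $u$ is an address and $i,j\in\{0,1\}$. Put
$$(i_1,j_1)=(0,0),\qquad (i_2,j_2)=(1,1),\qquad (i_3,j_3)=(0,1).$$
For $k=1,2,3$, let $\lambda_k(u,i)$ be $u_k$ if $u$ is a rule and $i=i_k$, and $u$ otherwise. Let $\rho_k(u,j)$ be $u_k$ if $u$ is a rule and $j=j_k$, and $u$ otherwise. The \emph{$k$th key} of $(u,i,j)$ is the pair $(\lambda_k(u,i),\rho_k(u,j))$.

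For a statement $\alpha$, the states with $k$th key $(\alpha,\alpha)$ form the set
$$E_{k,\alpha}=\{(\alpha,i,j)\mid i,j\in\{0,1\}\}\cup\{(u,i_k,j_k)\mid u\text{ a rule with }u_k=\alpha\}.$$
Any other state $(u,i,j)$ has the rule $u$ as an entry of its $k$th key. That key then determines $u$, $i$ and $j$, so no other state shares it.

Code addresses by bit strings of a common polynomial length, and construct three polynomial size circuits with fan-in at most two. The first checks that a string codes an address $u$. The second computes the $\lambda_k(u,i)$ from $u$ and $i$. The third computes the $\rho_k(u,j)$ from $u$ and $j$. Let $V_0$ consist of the bits of $u$ and the gates of the first circuit, $V_1$ of $i$ and the gates of the second, and $V_2$ of $j$ and the gates of the third. Let $\Gamma$ say that all gates have their correct values and that the first circuit outputs $1$, and add the clause $x\lor\lnot x$ for each variable $x$. Let $K_k$ consist of the output gates for $\lambda_k$ and $\rho_k$.

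Solutions now correspond bijectively to states. Condition (S1) asks for closure under equality of $k$th keys, for each $k$. Condition (S2) asks that $(u,i',j)\in S$ whenever $(u,i,j),(u,i',j')\in S$. Let $\sigma_0$ be $(\top,0,0)$, and let $S$ be the least saturated set containing it. We claim that
\begin{equation}\label{derivable}
(\alpha,0,0)\in S\quad\text{iff}\quad\alpha\text{ is derivable}.
\end{equation}

Suppose that $u$ is a rule and that $(u_1,0,0),(u_2,0,0)\in S$. The first two keys give $(u,0,0),(u,1,1)\in S$. Then (S2) gives $(u,0,1)\in S$, and the third key gives $(u_3,0,0)\in S$. This proves the implication from right to left, by induction.

For the converse, let $S'$ consist of
\begin{itemize}
\item the states $(\alpha,i,j)$ with $\alpha$ a derivable statement,
\item the states $(u,i_k,j_k)$ with $u$ a rule and $u_k$ derivable, and
\item the states $(u,1,0)$ with $u$ a rule and both $u_1$ and $u_2$ derivable.
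\end{itemize}
A member of $E_{k,\alpha}$ is in $S'$ iff $\alpha$ is derivable, so (S1) holds. For (S2) it suffices to consider two states of $S'$ with the same address that differ in both bits. If the address is a statement, all four of its states are in $S'$. If it is a rule $u$, the bits are either $(0,0),(1,1)$ or $(0,1),(1,0)$. In both cases $u_1$ and $u_2$ are derivable. So $u_3$ is derivable, and again all four states are in $S'$. Hence $S\subseteq S'$, and \eqref{derivable} follows.

Finally, let $\sigma_1$ be $(\alpha,0,0)$, where $\alpha$ is the initial configuration. The system can be constructed in polynomial time, and it is positive iff the input is accepted.
\end{proof}

\subsection{Marking solutions}

To express (S1) by atoms, we let the closure generate \emph{all} solutions, and use one extra variable to mark those in $S$. Each clause gets a block of variables which, when in use, certifies the clause and holds its variables fixed. The mark can then move only between fully certified assignments. Such blocks are in the spirit of the gadgets used for reconfiguration problems \cite{HD}.

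\begin{prop}\label{membership}
The following problem is $\EXP$-hard: given a set $D$ of multivalued dependence atoms, a Boolean team $T$ and a Boolean assignment $g$, decide whether $g\in\cl_D(T)$.
\end{prop}
\begin{proof}
Take an exchange system. For each clause $\kappa$, with set of variables $\var(\kappa)$, introduce a block $W_\kappa$ of new variables: a \emph{status} $c_\kappa$, and a copy $w_{\kappa,x}$ of each $x\in\var(\kappa)$. Let $U$ consist of $V$, all the blocks, and a \emph{marker} $m$.

Suppose that $\sigma:V\to\{0,1\}$ satisfies $\Delta\subseteq\Gamma$, and that $b\in\{0,1\}$. We write $\row{\sigma,\Delta,b}$ for the following assignment on $U$. It is $\sigma$ on $V$ and $b$ at $m$. For $\kappa\in\Delta$ it has $c_\kappa=1$ and $w_{\kappa,x}=\sigma(x)$. For $\kappa\notin\Delta$ it is zero on $W_\kappa$.

Let $W$ be the union of the blocks of those clauses that contain a variable from $V_1$. The set $D$ consists of the atoms
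\begin{align}
&\mvd{\textstyle\bigcup\{W_\kappa\mid x\in\var(\kappa)\}}{x} && (x\in V),\label{a1}\\
&\mvd{\var(\kappa),\,m}{W_\kappa} && (\kappa\in\Gamma),\label{a2}\\
&\mvd{K_k,\,\{c_\kappa\mid\kappa\in\Gamma\}}{m} && (k=1,2,3),\label{a3}\\
&\mvd{V_0,\,m}{V_1,\,W}.\label{a4}
\end{align}
The team $T$ consists of
\begin{itemize}
\item $\row{\sigma,\emptyset,0}$, for the two constant assignments $\sigma$;
\item for each clause $\kappa$ and each assignment on $\var(\kappa)$ satisfying $\kappa$, one $\row{\sigma,\{\kappa\},0}$ with $\sigma$ extending that assignment;
\item $\row{\sigma_0,\Gamma,1}$.
\end{itemize}
Let $S$ be the least saturated set containing $\sigma_0$, and put
$$X=\{\row{\sigma,\Delta,0}\mid \Delta\subseteq\Gamma,\ \sigma\text{ satisfies }\Delta\}\cup\{\row{\sigma,\Gamma,1}\mid\sigma\in S\}.$$
We show that $\cl_D(T)=X$. The proposition then follows from Lemma~\ref{exchange}, with $g=\row{\sigma_1,\Gamma,1}$.

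Clearly $T\subseteq X$. To see that $X$ satisfies $D$, let $s=\row{\sigma,\Delta,b}$ and $s'=\row{\sigma',\Delta',b'}$ be members of $X$ that agree on the left side of an atom.

\emph{Atom \eqref{a1}.} If a clause of $\Delta$ contains $x$, then its block shows that $\sigma(x)=\sigma'(x)$, and the exchange changes nothing. Otherwise $\Delta\neq\Gamma$, so $b=0$, and changing the value of $x$ in $s$ gives a member of $X$.

\emph{Atom \eqref{a2}.} Here $b=b'$, and $\sigma,\sigma'$ agree on $\var(\kappa)$. If $b=1$, the two blocks are equal. If $b=0$, the result is $\row{\sigma,\Delta\cup\{\kappa\},0}$ when $\kappa\in\Delta'$, in which case $\sigma$ satisfies $\kappa$. It is $\row{\sigma,\Delta\setminus\{\kappa\},0}$ when $\kappa\notin\Delta'$.

\emph{Atom \eqref{a3}.} We may assume that $b\neq b'$. Then one of $\Delta,\Delta'$ is $\Gamma$, and the statuses show that both are. So $\sigma$ and $\sigma'$ are solutions that agree on $K_k$, and one of them is in $S$. By (S1) both are, and $\row{\sigma,\Gamma,b'}\in X$.

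\emph{Atom \eqref{a4}.} Here $b=b'$. Put $\sigma''=\sigma[\sigma'/V_1]$. It agrees with $\sigma'$ on the variables of every clause that meets $V_1$, and with $\sigma$ on those of every other clause. So the result is $\row{\sigma'',\Delta'',b}$, where $\Delta''$ follows $\Delta'$ on clauses of the first kind and $\Delta$ on the others. If $b=1$, then $\Delta''=\Gamma$, and $\sigma''\in S$ by (S2).

Thus $\cl_D(T)\subseteq X$. Conversely, from the first two members of $T$ the atoms \eqref{a1} generate every $\row{\sigma,\emptyset,0}$. By \eqref{a2} and the second group of members of $T$, we can then add clauses satisfied by $\sigma$ one at a time. So every member of $X$ with $m=0$ is in the closure. It follows that the set of solutions $\sigma$ with $\row{\sigma,\Gamma,1}\in\cl_D(T)$ satisfies (S1), by \eqref{a3}. This set also satisfies (S2), by \eqref{a4}, and it contains $\sigma_0$. Hence it includes $S$.
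\end{proof}

\section{The triangle}\label{sec:triangle}

In a triangle, each variable lies outside exactly one component. After renaming values, the assignments $t_1,t_2,t_3$ of Lemma~\ref{chase} are therefore the characteristic functions of $Z_1,Z_2,Z_3$. So a triangle amounts to three Boolean assignments such that each variable is $1$ in exactly one of them, and the question is whether they generate $\mathbf 0$. In particular, the answer does not change if only Boolean teams are considered.

Fix an instance $D,T,g$ of the problem in Proposition~\ref{membership}, over a nonempty set $U$ of variables. We construct a set $D'$ of atoms over a new set of variables, together with assignments $t_1,t_2,t_3$ of the kind just described.

The plan is to let $t_1$ and $t_2$ generate all Boolean assignments on $U$. The third assignment supplies locks that freeze these. A locked member of $T$ can be marked, and marked assignments perform the exchanges of $D$. Once $g$ is marked, two further exchanges produce $\mathbf 0$.

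\subsection{Registers}

A \emph{register} $r$ is a pair of variables $r^0,r^1$. We say that it \emph{holds} $0$, $1$ or the \emph{wildcard} $*$ when their values are $(0,1)$, $(1,0)$ or $(0,0)$, respectively. Thus
$$r^b=0\quad\text{iff}\quad r\text{ holds }b\text{ or }*.$$
If $r$ holds a bit in each of two assignments, then agreement on either of its variables means that the bits are equal. The wildcard agrees on $r^b$ with the bit $b$, and not with the other bit.

The new variables are those of a \emph{data} register $d_x$ and two \emph{lock} registers $l_{x,0},l_{x,1}$ for each $x\in U$, those of a \emph{marker} register $m$, and two single variables $y_2,y_3$. The three assignments are as follows.
$$\begin{array}{c|ccccc}
 & d_x & l_{x,b} & m & y_2 & y_3\\ \hline
t_1 & 0 & 0 & 0 & 0 & 0\\
t_2 & 1 & * & 1 & 1 & 0\\
t_3 & * & 1 & * & 0 & 1
\end{array}$$
Each register holds each of $0,1,*$ once, so each variable is $1$ in exactly one row, as required. In $\mathbf 0$ every register holds $*$.

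Inside an atom, a register without a superscript stands for both of its variables. For $A\subseteq U$, let $d_A$ and $l_A$ be the sets of variables of the data and lock registers of the members of $A$. Put
\begin{gather*}
L_t=\{l_{x,t(x)}^1,\ l_{x,1-t(x)}^0\mid x\in U\}\quad(t\in T),\qquad G=\{d_x^{g(x)}\mid x\in U\},\\
L^c=\{l_{x,b}^c\mid x\in U,\ b\in\{0,1\}\}\quad(c=0,1).
\end{gather*}
The set $D'$ consists of the atoms
\begin{align}
&\mvd{l_{x,0}^0,\ l_{x,1}^0,\ y_3}{d_x} && (x\in U),\label{b1}\\
&\mvd{d_x^b,\ m^0,\ y_2}{l_{x,b}} && (x\in U,\ b\in\{0,1\}),\label{b2}\\
&\mvd{L_t,\ y_3}{m} && (t\in T),\label{b3}\\
&\mvd{d_A,\ m,\ y_2,\ y_3}{d_B,\ l_B} && (\mvd AB\in D),\label{b4}\\
&\mvd{G,\ m^1,\ y_2}{y_3},\label{b5}\\
&\mvd{L^1,\ y_3}{L^0}.\label{b6}
\end{align}
It can be constructed in polynomial time.

For $s:U\to\{0,1\}$ and $c\in\{0,1\}$, let $\row{s,c}$ be the following \emph{locked} assignment. It has $y_2=y_3=0$, and $m$ holds $c$. For each $x$, the register $d_x$ holds $s(x)$, the register $l_{x,s(x)}$ holds $1$, and $l_{x,1-s(x)}$ holds $0$.

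\subsection{The reduction}

\begin{lemma}\label{yes}
If $g\in\cl_D(T)$, then $\mathbf 0\in\cl_{D'}(\{t_1,t_2,t_3\})$.
\end{lemma}
\begin{proof}
Let $Y$ be the closure, and let $s:U\to\{0,1\}$. Starting from $t_1$, use \eqref{b1} with $t_2$ to put $1$ in each $d_x$ with $s(x)=1$. Then use \eqref{b2} with $t_3$ to put $1$ in each $l_{x,s(x)}$. At every step both assignments are zero on the left side of the atom. Hence $\row{s,0}\in Y$.

For $t\in T$, both $\row{t,0}$ and $t_2$ are zero on $L_t$ and at $y_3$. So $\row{t,1}\in Y$, by \eqref{b3}. By \eqref{b4}, the team $\{s\mid\row{s,1}\in Y\}$ satisfies $D$. It therefore contains $g$.

Both $t_3$ and $\row{g,1}$ are zero on $G$ and at $m^1$ and $y_2$. By \eqref{b5}, $Y$ contains the assignment $t_3'$ obtained from $t_3$ by setting $y_3$ to $0$. Now $t_3'$ is zero everywhere outside $L^0$, and $t_2$ is zero on $L^0$, on $L^1$ and at $y_3$. So \eqref{b6} gives $\mathbf 0=t_3'[t_2/L^0]\in Y$.
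\end{proof}

For the converse we need a team that accounts for all exchanges, including the unintended ones.

\begin{lemma}\label{no}
If $g\notin\cl_D(T)$, then $\mathbf 0\notin\cl_{D'}(\{t_1,t_2,t_3\})$.
\end{lemma}
\begin{proof}
Put $C=\cl_D(T)$. Let $Y$ be the union of the following four teams.
\begin{itemize}
\item $Y_0$ contains the assignments in which $y_2=y_3=0$, the marker holds $0$, the data and locks hold bits, and $d_x$ holds $b$ whenever $l_{x,b}$ holds $1$.
\item $Y_1=\{\row{s,1}\mid s\in C\}$.
\item $Y_2$ contains the assignments in which $y_2=1$, $y_3=0$, the locks hold $*$, and the data and marker hold arbitrary bits.
\item $Y_3$ contains the assignments in which $y_2=0$, $y_3=1$, the data and marker hold $*$, and the locks hold arbitrary bits.
\end{itemize}
Then $t_1\in Y_0$, $t_2\in Y_2$, $t_3\in Y_3$ and $\mathbf 0\notin Y$. It remains to show that $Y$ satisfies $D'$. Let $v,v'\in Y$ agree on the left side of an atom, and let $v''$ be $v$ with the right side taken from $v'$.

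\emph{Atom \eqref{b1}.} If both are in $Y_3$, their data are equal. Otherwise neither is, and $d_x$ holds a bit in both. If some $l_{x,b}$ holds $1$ in $v$, then it does so in $v'$, and $d_x$ holds $b$ in both. If neither lock of $x$ holds $1$ in $v$, then $v\in Y_0\cup Y_2$, and $v$ stays in its part whichever bit is put in $d_x$.

\emph{Atom \eqref{b2}.} If both are in $Y_2$, their locks are equal. Otherwise neither is, and agreement on $m^0$ leaves two cases. In the first, both are in $Y_1$. Then they have the same bit in $d_x$, and hence the same bit in $l_{x,b}$. In the second, both are in $Y_0\cup Y_3$, and $l_{x,b}$ holds a bit in $v'$. If that bit is $0$, or if $v\in Y_3$, then $v''$ is in the same part as $v$. If it is $1$ and $v\in Y_0$, then $d_x$ holds $b$ or $*$ in $v'$. So $d_x^b=0$ in both assignments, $d_x$ holds $b$ in $v$, and $v''\in Y_0$.

\emph{Atom \eqref{b3}.} If both are in $Y_3$, their markers are equal. Otherwise neither is, and both markers hold bits. If $v\in Y_2$, then $v''\in Y_2$. So let $v\in Y_0\cup Y_1$. If the marker of $v'$ holds $0$, then $v''\in Y_0$. If it holds $1$, there are two cases. When $v'=\row{s,1}\in Y_1$, the assignment $v$ has the same locks as $v'$, because $L_t$ contains one variable of every lock. These locks determine the data, so $v''=\row{s,1}$. When $v'\in Y_2$, the assignment $v$ is zero on $L_t$. Its locks, and hence its data, are then those of $\row{t,0}$. So $v''=\row{t,1}$, which is in $Y_1$ since $T\subseteq C$.

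\emph{Atom \eqref{b4}.} Agreement on $m,y_2,y_3$ puts $v$ and $v'$ in the same part. The conditions on data and locks in $Y_0$, $Y_2$ and $Y_3$ concern each $x$ separately, so the exchange preserves them. It preserves $Y_1$ because $C$ satisfies $\mvd AB$.

\emph{Atom \eqref{b5}.} It suffices to show that $v$ and $v'$ agree on $y_3$. Otherwise one of them is in $Y_3$, and so both are zero on $G$ and at $m^1$ and $y_2$. The other one has $y_2=y_3=0$ and $m^1=0$, so it is in $Y_1$. Being zero on $G$, it is $\row{g,1}$. This contradicts $g\notin C$.

\emph{Atom \eqref{b6}.} If neither assignment is in $Y_2$, all their locks hold bits, and agreement on $L^1$ gives agreement on $L^0$. If both are in $Y_2$, their locks are equal. If exactly one is in $Y_2$, then the other is in $Y_0\cup Y_1$ and is zero on $L^1$. All its locks then hold $1$, which is impossible, since $d_x$ cannot hold both $0$ and $1$.
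\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1) and (3)]
Let $Z_i$ be the set of new variables at which $t_i$ is $1$. By Lemmas \ref{chase}, \ref{yes} and \ref{no},
$$D'\models\triangle(Z_1,Z_2,Z_3)\quad\text{iff}\quad g\in\cl_D(T).$$
So Proposition~\ref{membership} gives the lower bound in (1). It also gives the lower bound in (3), since atoms are join dependencies with two components. Both upper bounds come from Lemma~\ref{chase}.
\end{proof}

\section{Other shapes}\label{sec:shapes}

Every cyclic shape contains one of two minimal obstructions, and each of these can imitate the triangle. Passing through these obstructions is a familiar method. It is used, for instance, in the dichotomy of Atserias and Kolaitis for the consistency of bags \cite{AK}.

\begin{proof}[Proof of Theorem \ref{main}(2)]
Suppose first that $H=(N,E)$ is acyclic. By \cite{BFMY}, the join dependency over $N$ whose components are the edges is equivalent to a finite set of multivalued dependence atoms. Given $h:U\to N$, regard the values of the variables placed at a vertex as a single value. This shows that $J_h$ is equivalent to the set of corresponding atoms $\mvd{h^{-1}[A]}{h^{-1}[B]}$. Each of them can be tested in polynomial time \cite{Bee}.

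Now let $H$ be cyclic. The upper bound is Lemma~\ref{chase}. For the lower bound we transform an instance $D$, $\triangle=\triangle(Z_1,Z_2,Z_3)$ into an instance $D^*,J^*$ of $\Imp(H)$. There are two cases.

\emph{Case 1: some set of pairwise adjacent vertices lies in no edge.} Take a minimal such set $\{a_1,\ldots,a_n\}$. Then $n\geq3$, and each subset of size $n-1$ lies in an edge. Place $Z_1,Z_2,Z_3$ at $a_1,a_2,a_3$, and a new variable $z_i$ at $a_i$ for $4\leq i\leq n$. After redundant components are dropped, $J^*$ has one component for each $i\leq n$, consisting of all variables not placed at $a_i$. Obtain $D^*$ by adding all the $z_i$ to the left side of every atom of $D$.

Suppose that $D\models\triangle$, that $X$ satisfies $D^*$, and that $u$ is in the join of the projections of $X$ given by $J^*$. The members of $X$ that agree with $u$ on all the $z_i$ form a team which, restricted to the old variables, satisfies $D$ and hence $\triangle$. This team contains the witnesses for the first three components. So $u\in X$.

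Conversely, let $X$ be a Boolean team that satisfies $D$, and let $u\notin X$ be in the join of its three projections. Let $X^*$ consist of the members of $X$ extended by zeros, together with one extension of $u$ for each $i\geq4$, in which $z_i$ is $1$ and the other new variables are $0$. Each of these extensions of $u$ is the only member of $X^*$ with its values on the new variables. So $X^*$ satisfies $D^*$. The extension of $u$ by zeros is in the join given by $J^*$, but not in $X^*$.

\emph{Case 2: there is a chordless cycle $a_1,\ldots,a_n$ with $n\geq4$.} Place $Z_1$ and $Z_2$ at $a_1$ and $a_2$, and disjoint copies $C_3,\ldots,C_n$ of $Z_3$ at the remaining vertices of the cycle. An edge meets the cycle in at most two vertices, which are consecutive, so
$$J^*=\jd{Z_1\cup Z_2,\ Z_2\cup C_3,\ C_3\cup C_4,\ \ldots,\ C_{n-1}\cup C_n,\ C_n\cup Z_1}.$$
Obtain $D^*$ from $D$ by replacing each variable of $Z_3$ by all its copies, and adding the atoms $\mvd{C_i}{C_j}$ for $3\leq i,j\leq n$.

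Suppose that $D\models\triangle$, that $X$ satisfies $D^*$, and that $u$ is in the join given by $J^*$. Put $C=C_3\cup\dots\cup C_n$. Start from a member of $X$ that agrees with $u$ on $Z_2\cup C_3$. For $i=3,\ldots,n-1$, apply $\mvd{C_i}{C_{i+1}}$ with a member that agrees with $u$ on $C_i\cup C_{i+1}$. The result agrees with $u$ on $Z_2\cup C$. Going the other way round the cycle gives a member that agrees with $u$ on $Z_1\cup C$, and we already have one that agrees with $u$ on $Z_1\cup Z_2$. If the copies of each variable of $Z_3$ are regarded as a single variable, then $X$ satisfies $D$, and hence $\triangle$. So $u\in X$.

Conversely, let $X$ satisfy $D$, and let $u\notin X$ be in the join of its three projections. In $X$ and in $u$, give every copy of a variable the value of the original. The resulting team satisfies $D^*$, since agreement on $C_i$ implies agreement on $C_j$. The resulting assignment is in the join given by $J^*$, but not in the team.
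\end{proof}

We can now return to quantifiers. Let $D$ and $J$ be over $\bar v=v_1,\ldots,v_n$, and let $\delta$ be the conjunction of the atoms in $D$. For a monotone quantifier $Q$ of type $\langle n\rangle$, the \emph{$J$-reading} of $Q\bar v\,R(\bar v)$ says that $R$ includes a member of $Q_M$ that satisfies $J$. In other words, a witness can be obtained by choosing one relation for each component and joining the choices. For $J=\jd{\{x\},\{y\}}$ this is the product reading of the introduction.

\begin{prop}
It is $\EXP$-complete to decide, given $D$ and a triangle $J$, whether $Q\bar v\,(\delta\land R(\bar v))$ entails the $J$-reading for every monotone $Q$.
\end{prop}
\begin{proof}
If $D\models J$, a witness for the sentence is a witness for the $J$-reading. Otherwise there is a Boolean team $X$ that satisfies $D$ but not $J$. Let $R$ be $X$, and let $Q$ be ``for at least $|X|$ tuples''. The only possible witness is $X$ itself, so the sentence is true and the $J$-reading is false. Now apply Theorem~\ref{main}(1).
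\end{proof}

\section{Conclusion and discussion}

We have shown that the lossless join problem for multivalued dependencies is $\EXP$-complete, and that for decompositions of a fixed shape acyclicity is the exact boundary of tractability. In the categorical terms suggested in \cite{Eng}, an atom says that a square of projections is a pullback, and a join dependency says that a team is the limit of a larger diagram of its projections. The theorem measures the cost of passing from the first kind of information to the second.

Unlike NP-hardness, the new lower bound rules out efficient algorithms unconditionally. By the time hierarchy theorem there is an $\varepsilon>0$ such that no deterministic algorithm decides implication of triangles in time $2^{n^\varepsilon}$ on inputs of size $n$. There is also a consequence for axiomatizations. Unless $\mathrm{NP}=\EXP$, no sound and complete calculus for these implications has derivations that are of polynomial size and can be checked in polynomial time.

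Several atoms in our reductions have long left sides.

\begin{que}
Does the problem remain $\EXP$-complete if the left sides of the atoms have bounded size? If so, what is the least such bound?
\end{que}

We have evaluated all atoms over one set of variables. In a formula, atoms at different positions of a quantifier prefix see different sets of variables, and these sets form a chain.

\begin{que}
What is the complexity of implication between multivalued dependence atoms whose sets of variables form a chain?
\end{que}

Finally, our results concern the atom and monotone quantifiers. They do not address the questions in \cite{Eng} on truth conditions for non-monotone quantifiers.

\end{document}
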